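\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim*}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\newcommand{\blue}{\mathrm{blue}}

\title{\vspace{-1cm}Nearly tight bounds for locally Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1cm}

\begin{abstract}
Erd\H{o}s and Hajnal asked for the least $m$ such that some $n$-vertex graph has a clique and an independent set of size $\log n$ inside every set of $m$ vertices. This $m$ was known to lie between $\Omega((\log n)^3/\log\log n)$ and $2^{2^{(\log\log n)^{1/2+o(1)}}}$. We show that $m=2^{(\log\log n)^{2-o(1)}}$. The upper bound improves a theorem of Alon, Buci\'c and Sudakov. The lower bound confirms their suspicion that no fixed power of $\log n$ is enough, and gives a negative answer to the question of Erd\H{o}s whether $(\log n)^3$ is. Our construction is a random graph on binary strings, and the lower bound combines minimax and entropy arguments.
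\end{abstract}

\section{Introduction}

Erd\H{o}s and Szekeres \cite{ES} proved that every graph on $n$ vertices has a clique or an independent set of size $\frac12\log n$, and Erd\H{o}s \cite{E47} used the random graph to show that this is tight up to a constant factor. The random graph has homogeneous sets of logarithmic size of both kinds, but they are spread thinly: one needs about $\sqrt n$ vertices to be sure of seeing a clique of size $\log n$. How much more evenly can large cliques and independent sets be spread over a graph?

Erd\H{o}s and Hajnal \cite{E91} made this precise as follows. Let $m_G(k)$ be the least $m$ such that every set of at least $m$ vertices of $G$ contains a clique and an independent set, each of size at least $k$. Let $m_n(k)$ be the minimum of $m_G(k)$ over graphs with $n$ vertices. Graphs for which $m_G(k)$ is small are called \emph{locally Ramsey}. Erd\H{o}s drew particular attention to $k=\log n$, and asked whether $m_G(\log n)$ can be as small as $(\log n)^3$.

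Alon and Sudakov \cite{AS} proved that $m_n(\log n)=\Omega((\log n)^3/\log\log n)$, which just fails to settle this question. In the other direction, Alon, Buci\'c and Sudakov \cite{ABS} alternated lexicographic powers with random perturbations to show that
\[ m_n(\log n)\le 2^{2^{(\log\log n)^{1/2+o(1)}}}. \]
They suspected that $m_n(\log n)$ exceeds every fixed power of $\log n$. To our knowledge neither bound has been improved since; see \cite{BHW,BS} for work on related local conditions. Our main result improves both.

\begin{thm}\label{thm:main}
There is a constant $\gamma>0$ such that for all sufficiently large $n$,
\[ 2^{\gamma(\log\log n)^2/\log\log\log n}\le m_n(\log n)\le 2^{(8+o(1))(\log\log n)^2}. \]
\end{thm}

In particular, the answer to the question of Erd\H{o}s is negative, and it stays negative if $3$ is replaced by any constant. The two exponents in Theorem~\ref{thm:main} differ by a factor of order $\log\log\log n$, which we have not been able to remove.

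Theorem~\ref{thm:main} is the case $k=\log n$ of the next two results. The first holds for all values of the parameters.

\begin{thm}\label{thm:upper}
For all $n,k\ge2$ we have $m_n(k)\le(50k\log n)^{4\lceil\log k\rceil}$.
\end{thm}

For $\log n\le k\le n$ this gives $\log\log m_n(k)\le2\log\log k+O(1)$, where \cite{ABS} has $6\sqrt{\log\log n\log\log k}$. The second result shows that Theorem~\ref{thm:upper} is tight, up to a factor $O(\log\log\log n)$ in the exponent, whenever $k$ is at most polylogarithmic in $n$.

\begin{thm}\label{thm:lower}
There is a constant $\gamma>0$ such that for all sufficiently large $n$ and all $2\le k\le2^{(\log n)^{1/100}}$,
\[ \log m_n(k)\ge\gamma\,\frac{\log k\cdot\log\log n}{\log(\log k\cdot\log\log n)}. \]
\end{thm}

\textbf{Notation.} We view a graph as a red/blue colouring of a complete graph with vertex set $V$. For a colour $c$ we put $\chi_c(x,y)=1$ if $x\ne y$ and $xy$ has colour $c$, and $\chi_c(x,y)=0$ otherwise. We write $\log$ for the binary logarithm, $\ln$ for the natural one, and $J+u$ for $J\cup\{u\}$. We make no attempt to optimise constants.

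\section{Locally Ramsey graphs and prefixes}\label{sec:upper}

We will build cliques by repeated doubling. For this we need every large set to contain an almost red pair of large subsets, as well as an almost blue one.

\begin{lem}\label{lem:pairs}
Let $n\ge2$, $L=\lceil\log n\rceil$, $0<\eps<1$ and $\delta=\eps^2/(10L)^4$. There is a colouring of $K_n$ with the following property. For each colour $c$, every set $S$ of at least $1/\delta$ vertices has disjoint subsets $A,B$ of size at least $\delta|S|$ such that fewer than $\eps|A||B|$ edges between them fail to have colour $c$.
\end{lem}

The idea is as follows. The vertices are binary strings. We label a sparse random set of pairs of prefixes with colours, and an edge takes the colour of its \emph{longest} labelled pair of prefixes. Given $S$, we move down the binary tree to a level where $S$ has broken into many large pieces. Some two of them receive the label we want. Labels further up are then irrelevant, and labels further down are too rare to matter. The random labels play the part of the scrambling in \cite{ABS}. Looking for the place in the string where a set acquires its entropy is an idea familiar from the dispersers of Barak, Rao, Shaltiel and Wigderson \cite{BRSW}.

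\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
Let $V\subseteq\{0,1\}^L$ have size $n$, and put $p=\eps/(8L)$ and $s=\lceil10^3L^2/\eps^2\rceil$. For each $d\in[L]$ and each unordered pair of distinct strings of length $d$, independently, label the pair red with probability $p$, label it blue with probability $p$, and otherwise leave it unlabelled. Give the edge $xy$ the label of its prefixes of length $d$, for the largest $d$ for which they have one. If there is no such $d$, colour $xy$ red.

Fix $d$, a colour $c$, and $s$ vertices with distinct prefixes of length $d$. Call a pair of these vertices \emph{special} if its prefixes of length $d$ have label $c$. Call it \emph{overruled} if it is special and some pair of longer prefixes is labelled too. These events have probability $p$ and at most $2Lp^2=\eps p/4$ respectively, and different pairs of vertices depend on disjoint sets of labels. By Chernoff's inequality \cite{AlonSpencer}, there are more than $\frac p2\binom s2$ special pairs and fewer than $\frac{\eps p}2\binom s2$ overruled pairs, except with probability at most $2\exp(-\frac{\eps p}{12}\binom s2)\le2e^{-2Ls}$. There are at most $2L\cdot2^{Ls}$ choices of $d$, $c$ and the vertices. So we can fix a labelling for which, for every choice, less than an $\eps$-fraction of the special pairs are overruled, and special pairs exist.

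Now let $|S|\ge1/\delta$, and note that $1/\delta\ge8L^2s$. Let $S_\sigma$ be the set of elements of $S$ with prefix $\sigma$, and call $\sigma$ \emph{heavy} if $|S_\sigma|>|S|/(2Ls)$. The empty string is heavy, no string of length $L$ is, and there are fewer than $2L^2s$ heavy strings in all. Partition $S$ according to the shortest prefix that is not heavy. This gives fewer than $4L^2s$ parts $S_\sigma$, so the parts of size less than $\delta|S|$ cover less than half of $S$. Hence at least $Ls$ parts have size at least $\delta|S|$, and $s$ of these come from strings of the same length $d$.

Choose a uniformly random vertex from each of these $s$ parts. Which pairs of parts give special pairs does not depend on the choice. By averaging, there are two parts $A,B$ which give a special pair that is overruled with probability less than $\eps$. A special pair which is not overruled has colour $c$, so we are done.
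\end{proof}

The passage from dense pairs to cliques is standard; compare \cite{EH,FS}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $t=\lceil\log k\rceil$ and take the colouring from Lemma~\ref{lem:pairs} with $\eps=4^{-t}$. Fix a colour $c$. We show by induction on $j\le t$ that every set $S$ of size at least $(2/\delta)^j$ contains a clique of colour $c$ and size $2^j$. This suffices, since $2/\delta\le2(20kL)^4\le(48k\log n)^4$.

The case $j=0$ is trivial. For $j\ge1$ take $A,B\subseteq S$ from the lemma. By induction we can greedily cover at least half of $A$ by disjoint cliques of colour $c$ and size $2^{j-1}$, and likewise for $B$. Pick one clique on each side, uniformly and independently. A given edge between $A$ and $B$ joins the two cliques with probability at most $4^j/(|A||B|)$. So the expected number of edges of the wrong colour between them is less than $\eps4^j\le1$, and for some choice their union is the required clique.
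\end{proof}

\section{Saturated pairs and splits}\label{sec:splits}

We turn to the lower bound, which will follow by iterating the next lemma.

\begin{lem}\label{lem:key}
Let $a$ be a sufficiently large integer, let $w$ be a positive integer with $w^3\le a$, and let $r=2w^2$. For every colouring and every set $U$ of at least $e^{a^{10}}$ vertices, there are a colour $c$ and disjoint sets $U_1,\dots,U_a\subseteq U$ of size at least $e^{-a^{10}}|U|$ with the following property. Independent uniformly random vertices, one from each of any $r$ of the sets, form a clique of colour $c$ with probability at most $(a^7e^{-w/8000})^r$.
\end{lem}

What matters is that the exponent is superlinear in $r$. The bound therefore survives a union bound over subsets of the $U_i$ of size $e^{\Omega(w)}$, which can be far larger than $a$.

Let us outline the proof. We cannot hope to make a colour rare on all sizeable subsets of a pair $(U_i,U_j)$, since Section~\ref{sec:upper} shows how dense spots may be planted. Instead we arrange that the dense spots of different pairs do not line up. We do this by replacing pairs of sets by correlated random subsets, in such a way that no dense spot named in advance is likely to survive. We call this a \emph{split}. In this section we show that splits exist unless the pair has a special structure, which it cannot have in both colours. In Section~\ref{sec:entropy} we show that splitting all pairs in one colour makes cliques of that colour rare. In Section~\ref{sec:colour} we find many sets whose pairs can all be split in the same colour.

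From now on we fix a colouring and a large integer $a$, and put
\[ K=e^a,\qquad\eta=10^{-3}. \]
All sets of vertices under discussion are non-empty unless they are defined as remainders or unions, and we identify a set with the uniform distribution on it. We use the following fact: a distribution on $X$ with all probabilities at most $C/|X|$ is a mixture of subsets of size at least $|X|/(2C)$. Indeed, it is a mixture of subsets of size exactly $\max(1,\lfloor|X|/C\rfloor)$.

Given distributions $\mu,\nu$ on $V$ and functions $f,g:V\to[0,\infty)$, define the \emph{defect}
\[ \partial_c(f,g;\mu,\nu)=\frac{1+\E f(x)+\E g(y)}3-\big(\E f(x)g(y)\chi_c(x,y)\big)^{1/3}, \]
where $x\sim\mu$ and $y\sim\nu$ are independent. One should think of $f$ and $g$ as scaled indicators of two sets. A small defect says that both sets have the intended measure and that nearly all edges between them have colour $c$.

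The defect is convex in each of $\mu$ and $\nu$. Writing $\alpha=\E f(x)$ and $\beta=\E g(y)$, the AM--GM inequality gives $(\alpha\beta)^{1/3}\le(\beta+2\sqrt\alpha)/3$ and $(\alpha\beta/2)^{1/3}\le(\alpha+\beta+1/2)/3$. The first shows that the defect is at least $(1-\sqrt\alpha)^2/3\ge0$. Together, and by symmetry, they show that
\begin{equation}\label{eq:defect}
\partial_c(f,g;\mu,\nu)<\tfrac1{12}\quad\text{implies}\quad\alpha,\beta>\tfrac14\ \text{ and }\ \E f(x)g(y)\chi_c(x,y)>\tfrac12\alpha\beta.
\end{equation}

A pair of sets $(X,Y)$ is \emph{$(c,R)$-saturated} if there is a finitely supported random pair of functions $f,g:V\to[0,K]$ such that
\[ \E_{f,g}\,\partial_c(f,g;S,T)\le\tfrac1{100}\quad\text{whenever } S\subseteq X,\ T\subseteq Y,\ |S|\ge|X|/R,\ |T|\ge|Y|/R. \]
Note that if $(X,Y)$ is $(c,RR')$-saturated, then any pair of subsets of relative size at least $1/R'$ is $(c,R)$-saturated.

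\begin{lem}\label{lem:exclusive}
No pair is both $(\red,8K)$-saturated and $(\blue,8K)$-saturated.
\end{lem}

\begin{proof}
Suppose that $(X,Y)$ is, and let $(f,g)$ and $(f',g')$ be independent witnesses for red and blue. By Markov's inequality and \eqref{eq:defect}, with probability at least $0.88$ the averages of $f'$ on $X$ and of $g'$ on $Y$ exceed $1/4$. When this happens, the distributions $\mu$ on $X$ and $\nu$ on $Y$ proportional to $f'$ and $g'$ are mixtures of subsets of relative size at least $1/(8K)$. By convexity, $\E_{f,g}\,\partial_{\red}(f,g;\mu,\nu)\le1/100$. Applying Markov's inequality and \eqref{eq:defect} again, we see that with probability at least $0.76$,
\[ \sum_{x\in X,\,y\in Y}f(x)f'(x)g(y)g'(y)\chi_{\red}(x,y)>\frac12\sum_{x\in X,\,y\in Y}f(x)f'(x)g(y)g'(y). \]
By symmetry the same inequality with $\chi_{\blue}$ has probability at least $0.76$. But the two cannot hold together.
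\end{proof}

A random subset $S$ of $X$ is \emph{fair} if a uniformly random element of $S$ is uniformly distributed on $X$. A \emph{$c$-split} of $(X,Y)$ is a random pair $(S,T)$ of fair subsets of $X$ and $Y$, not necessarily independent, such that
\[ \E_{S,T}\,\partial_c(f,g;S,T)\ge\eta\quad\text{for all } f,g:V\to[0,K]. \]
It has \emph{loss $R$} if always $|S|\ge|X|/R$ and $|T|\ge|Y|/R$.

\begin{lem}\label{lem:split}
Let $R\ge2$. Suppose that no pair $X'\subseteq X$, $Y'\subseteq Y$ with $|X'|\ge0.9|X|$ and $|Y'|\ge0.9|Y|$ is $(c,R)$-saturated. Then $(X,Y)$ has a $c$-split with loss $2R$.
\end{lem}

\begin{proof}
Fix such $X',Y'$, and consider the vectors $(\partial_c(f,g;S,T))_{S,T}$, indexed by the pairs of subsets of $X'$ and $Y'$ of relative size at least $1/R$. No convex combination of these vectors has all coordinates at most $1/100$. By the minimax theorem there is a distribution $\pi_{X',Y'}$ on the pairs $(S,T)$ under which every $f,g:V\to[0,K]$ has expected defect at least $1/100$.

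Take a non-negative combination $\pi$ of the distributions $\pi_{X',Y'}$ of maximum total mass subject to
\[ \sum_{(S,T):\,x\in S}\frac{\pi(S,T)}{|S|}\le\frac1{|X|}\quad(x\in X),\qquad\sum_{(S,T):\,y\in T}\frac{\pi(S,T)}{|T|}\le\frac1{|Y|}\quad(y\in Y). \]
Let $X^*$ and $Y^*$ consist of the vertices where the inequalities are strict. If both had relative size at least $0.9$, we could add a small multiple of $\pi_{X^*,Y^*}$. So $\pi$ has mass at least $0.1$, and we scale it to have mass exactly $0.1$.

The slack in the inequalities is now a measure of mass $0.9$ on each of $X$ and $Y$. After normalising, each is a mixture of subsets of relative size at least $0.45\ge1/(2R)$. Adding to $\pi$ the product of these two mixtures, with weight $0.9$, gives a random pair of fair subsets. Defects are non-negative, so the expected defect is at least $0.1/100=\eta$.
\end{proof}

\section{Splits and entropy}\label{sec:entropy}

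A \emph{process} of length $N$ in $U$ produces sets $S_1,\dots,S_N\subseteq U$ in $N$ rounds. At the start of round $j$ the set $S_j$ is created, as an arbitrary function of the history. The round then has $2j-1$ steps, alternately \emph{solo} and \emph{joint}, starting with a solo step. Each step is a random choice among finitely many options, with a distribution that may depend on the history.
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item A solo step replaces $S_j$ by a fair random subset.
\item The $i$-th joint step, called \emph{step $(i,j)$}, replaces each of $S_i$ and $S_j$ by a fair random subset.
\end{itemize}
Fairness is meant conditionally on the history, and a step may leave the sets as they are. We say that step $(i,j)$ \emph{is a $c$-split} if, given the history before it, the new pair is a $c$-split of the old one. At the end we choose $x_i\in S_i$ uniformly and independently.

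\begin{lem}\label{lem:entropy}
Let $w^3\le a$, and let $I\subseteq[N]$ have size $2w^2$. Let $\mathcal E$ be the event that all steps $(i,j)$ with $i,j\in I$ are $c$-splits and the vertices $x_i$, $i\in I$, form a clique of colour $c$. Then $\mathcal E$ has probability at most $e^{-\eta w^3/4}$.
\end{lem}

Conditioning on a likely event reveals little information. So, once a few other vertices are known, the conditioning should act on a typical pair $x_u,x_j$ like a product $f(x_u)g(x_j)$ chosen before step $(u,j)$. This is exactly what a split rules out. Arguments of this kind appear in Raz's parallel repetition theorem \cite{Raz} and in correlation rounding \cite{BRS}.

We write $\KL$ for relative entropy, with natural logarithms, and use its standard properties \cite{CT}: the chain rule, convexity, monotonicity under taking marginals, superadditivity when the second argument is a product measure, and the inequality
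\begin{equation}\label{eq:gibbs}
\E_P\ln h\le\KL(P\,\|\,Q)+\ln\E_Qh\qquad(h\ge0).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $Q$ be the law of the process together with the vertices $x_i$. Suppose that $q=Q(\mathcal E)>e^{-\eta w^3/4}$, so that $q\ge2/K$. Let $P=Q(\cdot\mid\mathcal E)$ and $D=\KL(P\,\|\,Q)=\ln(1/q)$.

Number the steps consecutively, let $\omega_t$ be the history of the first $t$ steps, and let $\tau_j$ be the last step of round $j$. For $J\subseteq I$ write $x_J=(x_i)_{i\in J}$, and let $D(t,J)$ be the relative entropy of the law of $(\omega_t,x_J)$ under $P$ with respect to its law under $Q$. This is non-decreasing in $t$ and in $J$, and lies between $0$ and $D$.

Say that $J$ is \emph{settled} at time $t$ if its sets have been created and all steps $(i,j)$ with $i,j\in J$ have been made. Every later step changes at most one of these sets, and does so fairly. Backward induction on $t$ gives the following.
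\begin{itemize}
\item[($*$)] If $J$ is settled at time $t$, then under $Q$, given $\omega_t$, the vertices $x_i$, $i\in J$, are independent and uniform on the sets $S_i$ as they stand at time $t$.
\end{itemize}

\begin{claim*}
Let $u<j$ be in $I$, let $t$ be step $(u,j)$, and let $J\subseteq I\cap[u-1]$. Then
\[ \eta\le D(t,J+u+j)-D(t-1,J+j)+2D(t,J)-D(t-1,J)-D(t-1,J+u). \]
\end{claim*}

\begin{proof}
Condition both $P$ and $Q$ on a value $\mathcal G$ of $(\omega_{t-1},x_J)$ that has positive probability under $P$. Step $t$ is then a $c$-split. Let $\xi$ be its outcome and $(S,T)$ the new pair of sets. The set $J+u+j$ is settled at time $t$, and step $t$ does not change the sets indexed by $J$. So by ($*$), under $Q$ the outcome $\xi$ has the law prescribed by the split, and given $\xi$ the vertices $x_u,x_j$ are independent and uniform on $S,T$.

Let $f$ and $g$ be the densities of the laws of $x_u$ and $x_j$ under $P$ with respect to their laws under $Q$, extended by zero. Let $Z(\xi)$ be the average of $f(x)g(y)\chi_c(x,y)$ over $S\times T$. Under $P$ we always have $\chi_c(x_u,x_j)=1$. Apply \eqref{eq:gibbs} to $fg\chi_c$ given $\xi$, and then to $Z^{1/3}$, to get
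\begin{equation}\label{eq:step}
\E_P\ln f(x_u)+\E_P\ln g(x_j)\le\E_P\KL(P_{x_u,x_j\mid\xi}\,\|\,Q_{x_u,x_j\mid\xi})+3\KL(P_\xi\,\|\,Q_\xi)+3\ln\E_QZ^{1/3}.
\end{equation}
Since $f(x_u)$ and $g(x_j)$ have mean $1$ under $Q$, we have $\E_QZ^{1/3}=1-\E_Q\,\partial_c(f,g;S,T)$. So the last term of \eqref{eq:step} is never positive, and it is at most $-3\eta$ if $f,g\le K$. Both densities are at most $1/Q(\mathcal E\mid\mathcal G)$. The $P$-probability of those $\mathcal G$ for which this exceeds $K$ is at most $1/(qK)\le1/2$.

Now average \eqref{eq:step} over $\mathcal G$ according to $P$. By the chain rule we obtain
\[ D(t-1,J+u)+D(t-1,J+j)-2D(t-1,J)\le D(t,J+u+j)-D(t,J)+3\big(D(t,J)-D(t-1,J)\big)-\eta, \]
which rearranges to the claim.
\end{proof}

Let $I_1$ consist of the $w^2$ smallest elements of $I$, and let $I_2=I\setminus I_1$. Divide $I_1$ into $w$ blocks of $w$ consecutive elements. For a block $B=\{u_1<\dots<u_w\}$ write $B_l=\{u_1,\dots,u_l\}$. Given $j\in I_2$, let $t_l$ be step $(u_l,j)$, and put $t_0=t_1-1$. Sum the claim over $l=1,\dots,w$, with $u=u_l$ and $J=B_{l-1}$. As $t_l-1\ge t_{l-1}$, the first two terms contribute at most $D(t_w,B+j)-D(t_0,\emptyset)$. In the other three terms we may replace $t$ by $t_w$ and $t-1$ by $t_0$. This gives
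\begin{equation}\label{eq:block}
\eta w\le\big(D(t_w,B+j)-D(t_0,B)\big)+2\sum_{l=0}^{w-1}\big(D(t_w,B_l)-D(t_0,B_l)\big).
\end{equation}
We now sum \eqref{eq:block} over the $w^3$ pairs $(B,j)$, remembering that $t_0$ and $t_w$ depend on the pair.

The first bracket is at most
\[ \big(D(\tau_j,B+j)-D(\tau_j,B)\big)+\big(D(\tau_j,B)-D(\tau_{j-1},B)\big). \]
The first of these differences is the conditional relative entropy of $x_j$ given $(\omega_{\tau_j},x_B)$. By ($*$), the conditional law of $x_j$ under $Q$ does not change if we condition on all of $x_{I\cap[j-1]}$. So by convexity this difference is at most
\[ D(\tau_j,I\cap[j])-D(\tau_j,I\cap[j-1])\le D(\tau_j,I\cap[j])-D(\tau_{j-1},I\cap[j-1]). \]
Thus for fixed $B$ each of the two differences sums to at most $D$ over $j$. The first bracket contributes at most $2wD$ in total.

Next fix $l$. Let $\mathcal T_B$ be the set of steps from $(u_1,j)$ to $(u_w,j)$ inclusive, over \emph{all} rounds $j>\max I_1$. These sets are disjoint for different blocks. Put $C(t,J)=D(t,J)-D(t,\emptyset)\ge0$, the conditional relative entropy of $x_J$ given $\omega_t$. After round $\max I_1$, a step outside $\mathcal T_B$ does not change the sets indexed by $B_l$. By ($*$) and convexity, such a step cannot decrease $C(t,B_l)$. Hence
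\[ \sum_{t\in\mathcal T_B}\big(D(t,B_l)-D(t-1,B_l)\big)\le C(\tau_N,B_l)+\sum_{t\in\mathcal T_B}\big(D(t,\emptyset)-D(t-1,\emptyset)\big). \]
The left side is at least the sum of $D(t_w,B_l)-D(t_0,B_l)$ over $j\in I_2$. By superadditivity, the right side sums over the blocks to at most $C(\tau_N,I_1)+D(\tau_N,\emptyset)\le D$. So the second part of \eqref{eq:block} also contributes at most $2wD$.

Altogether $\eta w^4\le4wD$, which contradicts $D<\eta w^3/4$.
\end{proof}

\section{Keeping to one colour}\label{sec:colour}

Lemmas~\ref{lem:exclusive} and~\ref{lem:split} let us split pairs, but we do not get to choose the colour, and the available colour may change as the sets shrink. The next proposition overcomes this.

\begin{prop}\label{prop:process}
For every set $U$ there are a colour $c$ and a process of length at most $a^5$ in $U$ such that the following holds with probability at least $1/2$. There are $a$ indices such that all joint steps between them are $c$-splits and their final sets have size at least $e^{-29a^9}|U|$.
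\end{prop}

The proof follows the pattern of Erd\H{o}s and Szekeres \cite{ES}. We keep a family of disjoint cells from which new sets are drawn. If few cells form red-saturated pairs with the sets already chosen, we avoid those cells and use red splits. Otherwise we find a \emph{pivot}, that is, a set which forms a red-saturated pair with many cells. We keep only those cells, and split every later set against the pivot in blue. One complication is that saturation holds only for $90\%$ of the pivot, and the exceptional part depends on the cell. We control this by an energy increment, as in the regularity lemma \cite{Sz}.

\begin{proof}
Put
\[ \theta=\frac1{40a},\quad R_0=e^{4a^7},\quad R=e^{5a^7},\quad\Gamma=e^{6a^8},\quad h_l=e^{-7a^8l}|U|. \]
As $a$ is large, we have $R_0\ge(160K)^{a^5}$, $R\ge80KR_0$, $\Gamma\ge4(2R)^a$ and $h_l\ge4R_0\Gamma h_{l+1}$.

A \emph{population of level $l$} is a non-empty family $\cP$ of disjoint subsets of $U$, called \emph{cells}, each of size at least $h_l$. We write $Y$ for its union. The following notions are relative to $\cP$ and $l$.
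\begin{itemize}[itemsep=0pt,topsep=3pt]
\item A set $T$ is \emph{matched} to $X$ if it lies in a cell, $|T|\ge h_{l+1}$, and $(X',T)$ is $(\red,R)$-saturated for some $X'\subseteq X$ with $|X'|\ge0.9|X|$.
\item A set $X$ is \emph{good} if $|X|\ge h_{l+1}$ and some family of disjoint sets matched to $X$ covers at least $\theta|Y|$ vertices.
\item A set is \emph{barren} if it lies in a cell, has size at least $\Gamma h_{l+1}$, and has no good subset.
\end{itemize}

\medskip\noindent\textbf{Case 1:} \emph{for some population of level $l<4a$, there are disjoint barren sets covering at least $|Y|/4$ vertices.}

We run $a$ rounds, with trivial solo steps, in which every joint step is a red split with loss $2R$. Each set will start as at least half of a barren set, so its size will always be at least $\Gamma h_{l+1}/(2(2R)^a)\ge2h_{l+1}$.

At the start of round $j$, no earlier set $S_i$ is good. Let $Z_i$ be the union of a maximal family of disjoint sets matched to $S_i$, so that $|Z_i|<\theta|Y|$. The sets $Z_i$ together cover at most $|Y|/40$ vertices. So some barren set $W$ has at least half its vertices outside them, and we put $S_j=W\setminus\bigcup_{i<j}Z_i$. When step $(i,j)$ arrives, $S_i$ has not changed since the start of the round, and by maximality no subset of $S_j$ is matched to it. As $0.9|S_j|\ge h_{l+1}$, Lemma~\ref{lem:split} provides the required red split. The final sets have size at least $h_{4a}=e^{-28a^9}|U|$, so we are done.

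\medskip\noindent\textbf{Case 2:} \emph{there is no such population.}

We describe a process of length $a^5$ for the colour blue. It maintains a list of \emph{pivots} $i_1<\dots<i_l$ and populations $\cP_0=\{U\},\cP_1,\dots,\cP_l$. Here $\cP_b$ has level $b$, and each of its cells lies in a cell of $\cP_{b-1}$. Each $T\in\cP_b$ with $b\ge1$ comes with a fixed set $X_b(T)$ such that $(X_b(T),T)$ is $(\red,R)$-saturated. There is also a current population $\cP\subseteq\cP_l$ of level $l$, with union $Y$. Initially $l=0$ and $\cP=\{U\}$.

For $y\in Y$ and $1\le b\le l$, let $T$ be the cell of $\cP_b$ containing $y$, and put
\[ z_b(y)=\frac{|S_{i_b}\setminus X_b(T)|}{|S_{i_b}|}, \]
using the current set $S_{i_b}$. Let $\bar z_b$ be the average of $z_b$ over $Y$. Round $j$ starts with $S_j=Y$ and continues as follows. Parts (B), (C) and (D) make up its last solo step, and all steps not mentioned are trivial.
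\begin{enumerate}[label=(\Alph*),itemsep=2pt,topsep=3pt]
\item For $b=1,\dots,l$, do the following. Just before step $(i_b,j)$, let $T\in\cP_b$ be the cell containing a uniformly random element of $S_j$, and replace $S_j$ by $S_j\cap T$. If now $|S_j|\ge|T|/R_0$ and $z_b\le0.8$ on $S_j$, let step $(i_b,j)$ be a blue split with loss $160K$.
\item Partition $S_j$ into a maximal family of disjoint good subsets and a remainder. Replace $S_j$ by the part containing a uniformly random element. The round is \emph{successful} if this part is one of the good subsets and, throughout (A), $S_j$ filled at least a $1/R_0$ fraction of the last chosen cell (initially $U$).
\item The round is \emph{uneven} if the variances of $z_1,\dots,z_l$ over $Y$ now sum to more than $\theta^3$. If the round is successful and not uneven, make $j$ the next pivot $i_{l+1}$. Let $\cP_{l+1}$ be a family witnessing that $S_j$ is good, with the corresponding sets $X_{l+1}(T)\subseteq S_j$. Replace $\cP$ by $\cP_{l+1}$ and increase $l$ by one.
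\item Partition $Y$ according to the vector $(\lfloor z_b(y)/\theta^2\rfloor)_{b\le l}$. Each class is a union of cells. Keep only the class containing a uniformly random element of $Y$. If it has relative size less than $e^{-2a^2}$, \emph{abort}.
\end{enumerate}
Once we have aborted, or have finished a round with $4a$ pivots, the remaining rounds are trivial. We call the other rounds \emph{active}.

Let us check that the split in (A) exists. Write $S=S_{i_b}$ and $X=X_b(T)$. Since $i_b$ became a pivot, its set has shrunk by a factor of at most $(160K)^{a^5}\le R_0$, so $|S|\ge|X|/R_0$. Let $S'\subseteq S$ and $T'\subseteq S_j$ have relative size at least $0.9$. As $z_b\le0.8$, we have $|S'\cap X|\ge|S|/10$. Thus $S'\cap X$ and $T'$ have relative size at least $1/(10R_0)$ in $X$ and $T$, and they form a $(\red,8K)$-saturated pair. By Lemma~\ref{lem:exclusive} this pair is not $(\blue,8K)$-saturated, so $(S',T')$ is not $(\blue,80K)$-saturated. Now Lemma~\ref{lem:split} gives the split.

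There are at most $e^{a^2}$ classes in (D), so we abort with probability at most $a^5e^{-a^2}=o(1)$. Here and below, asymptotic notation refers to $a\to\infty$. Until we abort, $|Y|\ge(\theta e^{-2a^2})^{a^5}|U|\ge e^{-3a^7}|U|$.

\begin{claim*}
Given the history, an active round is successful with probability at least $1/3$.
\end{claim*}

\begin{proof}
Let $\rho$ be the fraction of the last chosen cell which $S_j$ fills. Initially $\rho\ge e^{-3a^7}$. When a new cell is chosen, the candidates $T$ are disjoint subsets of the previous cell. So those with $|S_j\cap T|<e^{-a}\rho|T|$ contain at most an $e^{-a}$ fraction of $S_j$. A split reduces $\rho$ by a factor of at most $160K$. Hence, except with probability $4ae^{-a}$, we have $\rho\ge e^{-3a^7}(160Ke^a)^{-4a}\ge1/R_0$ throughout (A). In that case $S_j$ enters (B) as a subset of a cell of $\cP$, of size at least $h_l/R_0\ge4\Gamma h_{l+1}$.

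Let $W$ be the union of a maximal family of disjoint barren sets, so $|W|<|Y|/4$. The remainder in (B) has no good subset. By maximality, fewer than $\Gamma h_{l+1}\le|S_j|/4$ of its vertices lie outside $W$. By fairness, the random element in (B) is uniformly distributed on $Y$. So the round fails with probability at most $4ae^{-a}+\frac14+\frac14\le\frac23$.
\end{proof}

Next we follow the averages $\bar z_b$. They are martingales during (A), by fairness, and during (D), and they do not change in (B). When a new pivot is chosen in (C), the set $Y$ is replaced by a subset of relative size at least $\theta$. By the Cauchy--Schwarz inequality, each existing $\bar z_b$ then moves by at most $\sqrt{\theta^3/\theta}=\theta$. This happens at most $4a$ times.

Consider $\Phi=\sum_b\bar z_b^2$, which lies between $0$ and $4a$. It decreases by at most $4a\cdot4a\cdot2\theta<a$ in total during (C), and elsewhere it does not decrease in expectation. Within a class of (D), each $z_b$ has variance at most $\theta^4$. So in an uneven round (D) increases $\Phi$ by at least $\theta^3-4a\theta^4=0.9\theta^3$ in expectation. It follows that the expected number of uneven rounds is $O(a^4)$. Every successful round is uneven or produces a pivot, so by the claim the expected number of active rounds is $O(a^4)$ as well. By Markov's inequality, with probability $1-o(1)$ we obtain $4a$ pivots within the $a^5$ rounds.

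Call the pivot $i_b$ \emph{spoiled} if $\bar z_b$ ever reaches $0.7$. This average starts at no more than $0.1$, and it is a martingale apart from jumps of total size at most $4a\theta=0.1$. By optional stopping, the $b$-th pivot exists and is spoiled with probability at most $2/7$. So the probability that more than $3a$ pivots are spoiled is at most $8/21$. Hence with probability at least $13/21-o(1)\ge1/2$ there are $a$ unspoiled pivots.

If $i_b$ is unspoiled, then (D) ensures that $z_b\le0.7+\theta^2\le0.8$ on all of $Y$ at the start of each later active round. The set $S_{i_b}$ does not change in round $j$ before step $(i_b,j)$. So this step is a blue split whenever round $j$ is successful, and in particular whenever $j$ is a later pivot. Finally, every pivot ends with a set of size at least $h_{4a}/R_0\ge e^{-29a^9}|U|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Run the process from Proposition~\ref{prop:process}. For each $r$-set of indices whose joint steps are all $c$-splits, take the probability that random vertices of its final sets form a clique of colour $c$. Let $\Sigma$ be the sum of these probabilities. By Lemma~\ref{lem:entropy}, $\E\Sigma\le a^{5r}e^{-\eta w^3/4}=(a^5e^{-w/8000})^r$. So there is an outcome for which the conclusion of the proposition holds and $\Sigma\le2(a^5e^{-w/8000})^r$.

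The $a$ final sets $S$ that it provides have size at least $e^{-29a^9}|U|\ge a$. Going through them in increasing order of size, we can choose disjoint subsets of size $\lfloor|S|/a\rfloor\ge|S|/(2a)\ge e^{-a^{10}}|U|$. This multiplies each clique probability by at most $(2a)^r$, and $2(2a)^r\le a^{2r}$.
\end{proof}

It remains to iterate Lemma~\ref{lem:key}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $L=\log n$ and put
\[ a=\lfloor L^{1/12}\rfloor,\qquad w=\lceil10^5\log k\cdot\ln a\rceil,\qquad r=2w^2. \]
Since $\log k\le L^{1/100}$, we have $w^3\le a$. Also $\log r=O(\log(\log k\cdot\log L))$, so it is enough to prove that $\log m_n(k)=\Omega(\log k\cdot\log L/\log r)$. If $k\le r$, this follows from $m_n(k)\ge L/2$, which holds because every graph has a homogeneous set of that size \cite{ES}. Otherwise let $t\ge1$ be the largest integer with $r^t<k$, so that $\log k/(2\log r)\le t\le\log k$.

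\begin{claim*}
Let $0\le i,j\le t$. Every set $U$ of at least $(2e^{a^{10}})^{i+j}$ vertices contains either $a^i$ vertices with no red clique larger than $r^i$, or $a^j$ vertices with no blue clique larger than $r^j$.
\end{claim*}

\begin{proof}
We use induction on $i+j$. If $i=0$ or $j=0$, a single vertex will do. Otherwise apply Lemma~\ref{lem:key} to $U$. By symmetry we may assume that it returns the colour red, and we may also assume that the second alternative fails in $U$. By induction we can then greedily cover at least half of each $U_b$ by disjoint sets of size $a^{i-1}$ with no red clique larger than $r^{i-1}$.

Let $A_b$ be one of these sets, chosen uniformly and independently for each $b\in[a]$. A given vertex of $U_b$ lies in $A_b$ with probability at most $2a^{i-1}/|U_b|$. So the expected number of red $r$-cliques with their vertices in $r$ different sets $A_b$ is at most
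\[ a^r(2a^{i-1})^r(a^7e^{-w/8000})^r\le(2a^{t+7}e^{-w/8000})^r<1, \]
because $w/8000\ge12t\ln a$. Fix a choice with no such clique. Then $\bigcup_bA_b$ has $a^i$ vertices, and each red clique in it meets fewer than $r$ of the sets $A_b$, so has size at most $r^i$.
\end{proof}

We have $(2e^{a^{10}})^{2t}\le n$, so the claim applies to the whole vertex set with $i=j=t$. It gives $a^t$ vertices which have no clique of size at least $k$ in one of the colours. Therefore $\log m_n(k)\ge t\log a=\Omega(\log k\cdot\log L/\log r)$.
\end{proof}

\section{Concluding remarks}

We have shown that $\log m_n(\log n)$ lies between $\Omega((\log\log n)^2/\log\log\log n)$ and $O((\log\log n)^2)$. It would be interesting to close this gap, and we expect the upper bound to give the right order. Both proofs work with a hierarchy in which each level multiplies the size of the set by a power of $\log n$. In the construction each level doubles the clique. In the lower bound we allow each level to multiply it by $r=(\log\log n)^{O(1)}$, and this is where the factor $\log\log\log n$ is lost. To avoid the loss, one would presumably have to share a single entropy budget among all the levels.

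For larger $k$ our bounds are further apart. For example, when $k=2^{(\log n)^{\alpha}}$ with $\alpha>0$ a small constant, they only place $\log m_n(k)$ between $\Omega(\log k)$ and $O((\log k)^2)$.

Finally, the labels in Section~\ref{sec:upper} are random, but we use only one simple property of them, concerning sets of $s$ vertices. It is natural to ask whether an explicit labelling can achieve a comparable bound.

\end{document}
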